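# Rationally connected spaces of rational loops

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the moduli spaces of rational curves which exhaust the space of rational loops in a complex projective manifold $X$. Take a family of free rational curves whose members through a general point form an irreducible space. We show that one very twisting surface, with a very free section of the right deformation type, makes the spaces of curves of large degree through any number of general points rationally connected. Nothing is assumed about the curves of minimal degree joining two points.

We also show that every Fano manifold of dimension at least 2 with positive second Chern character contains a very twisting surface. If such a manifold has Picard number one, and its minimal rational curves through a general point form an irreducible family, it is therefore strongly rationally simply connected.

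## 0. Introduction

The ground field is $\mathbb C$. A *very general* point is one outside a countable union of proper subvarieties.

### 0.1. Curved targets

Zakharevich [Z] interprets vertex operators as transformations of the space $\mathcal L^rX$ of rational maps $Z\dashrightarrow X$: they create a pole at a moving point. For $X=\mathbb P^1$ this space is exhausted by images of projective spaces, and his meromorphic functionals are defined on these families.

Now let $X$ be any projective manifold and $Z=\mathbb P^1$. The exhausting families become spaces of rational curves on $X$, and creating a pole becomes attaching a rational curve. A basic question about the birational geometry of $\mathcal L^rX$ is whether these spaces are still rationally connected, also after finitely many values of the loop are prescribed. A rational curve of loops is a loop with two-dimensional source, so this is also the first step towards a multidimensional theory. The property is due to de Jong and Starr [dJS1].

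**Definition 0.1.** $X$ is *strongly rationally simply connected* if for every $m\ge2$ some irreducible component of the space of $m$-pointed rational curves dominates $X^m$, with irreducible and rationally connected general fibre.

### 0.2. Twisting surfaces

Rational connectedness is certified by one very free curve. We look for a similar certificate one level higher.

A *family* $F$ is a nonempty irreducible open substack of the stack of nonconstant free maps $\mathbb P^1\to X$, taken up to reparameterization. Let $\pi\colon U\to F$ be the universal curve. The evaluation $\mathrm{ev}\colon U\to X$ is smooth. Denote the relative tangent bundles by $T_\pi$ and $T_{\mathrm{ev}}$. Let $M^e$ be the component of the space of rational curves which contains the $e$-fold covers of curves of $F$, and $M^e_m$ its $m$-pointed version (see Section 1.2).

**Definition 0.2.** A map $\zeta\colon\mathbb P^1\to U$ is *very twisting* if $\zeta^*T_{\mathrm{ev}}$ and $\zeta^*T_\pi$ are ample.

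Such a map is a ruled surface in $X$ with a section, and is also called a very twisting surface.

**Theorem 0.3.** *Let $F$ be a family on a projective manifold $X$. Assume:*

* **(C)** *the general fibre of $\mathrm{ev}\colon U\to X$ is irreducible;*
* **(T)** *there is a very twisting $\zeta$ such that $\mathrm{ev}\circ\zeta$ is very free and lies in some $M^\kappa$.*

*Then for every $m$ and all $e\gg0$, the evaluation $M^e_m\to X^m$ is dominant with irreducible, rationally connected general fibre. In particular, $X$ is strongly rationally simply connected.*

**Corollary 0.4.** *Under these assumptions there is a dense open $\Omega\subset X^m$ with the following property. Let $\varphi_1,\dots,\varphi_m\colon Z\dashrightarrow X$ be loops on a curve $Z$ of any genus, such that the image of $(\varphi_1,\dots,\varphi_m)$ meets $\Omega$. Then the points $\varphi_i\in X(\mathbb C(Z))$ lie on one rational curve defined over $\mathbb C(Z)$.*

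### 0.3. The second Chern character

A Fano manifold is *2-Fano* if $\mathrm{ch}_2(T_X)\cdot S>0$ for every surface $S\subset X$. Heuristically, $\mathrm{ch}_2$ transgresses to the first Chern class of the loop space, so the loop space of a 2-Fano manifold should behave like a Fano manifold. De Jong and Starr [dJS2] introduced positivity of $\mathrm{ch}_2$ with this in mind. Whether it implies some version of rational simple connectedness is asked in [AC2, Questions 1.1].

A *minimal family* is the free locus of a dominating component of the space of rational curves whose members through a general point form a proper variety. Every Fano manifold has one.

**Theorem 0.5.** *Let $X$ be a 2-Fano manifold of dimension at least 2. Every minimal family on $X$ has a very twisting $\zeta$ with $\mathrm{ev}\circ\zeta$ in some $M^\kappa$.*

**Corollary 0.6.** *A 2-Fano manifold of Picard number one, with a minimal family satisfying (C), is strongly rationally simply connected.*

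**Example 0.7.** Let $X\subset\mathbb P^N$ be any smooth complete intersection of dimension at least 3 and degrees $d_i\ge2$, with $\sum d_i^2\le N$. It is 2-Fano of Picard number one. Its lines through a general point form a complete intersection of positive dimension. Hence Corollary 0.6 applies.

I could not remove the two extra hypotheses of Corollary 0.6, although I know of no 2-Fano manifold violating either. Existence of rational points over function fields of surfaces is not treated here.

### 0.4. The plan

In Section 1 we introduce an operator $V$ which attaches a curve of $F$, and prove that our spaces are irreducible. If one of them is not rationally connected, it carries a nonconstant meromorphic functional with values in a non-uniruled variety $Q$. In Section 2 we show that such a functional stays dominant on the image of $V$.

In Section 3 we use concatenation of curves in two ways. A trace argument shows that our spaces have no holomorphic 1-forms. On the other hand, concatenation dominates $Q$ in each variable separately, and this produces $\dim Q$ such forms. Theorem 0.3 follows. In Section 4 we prove Theorem 0.5.

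### 0.5. Alternative approaches

Twisting surfaces were introduced by Harris and Starr [HS]. The components $M^e$, and the use of pencils on twisting surfaces to reach the boundary, come from [dJS1]. There, as in [dJHS], twisting provides an induction step. The base of the induction is a separate input: rational connectedness of a space of minimal curves, or of chains of lines, through two points. Section 3 makes this input unnecessary.

Earlier theorems treat particular classes. Strong rational simple connectedness of complete intersections was obtained in [dJS1] and [DeL] under stronger degree bounds or genericity hypotheses, such as smoothness of the scheme of lines. Homogeneous spaces, weighted complete intersections and horospherical varieties are treated in [dJHS], [Min] and [Hor]. For general 2-Fano manifolds, [dJS2] and [AC1] produce rational surfaces through a general point; we rely on [AC1].

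The deduction of Corollary 0.4 follows [Has] and [Pir]. For an analytic counterpart with loops on a circle, see [LS].

## 1. Spaces of curves

In this section we set up the moduli spaces and prove that they are irreducible.

### 1.1. Conventions

The *summands* of a bundle $\bigoplus\mathcal O(a_i)$ on $\mathbb P^1$ are the numbers $a_i$. A rational curve is *free* if the summands of the tangent bundle on it are $\ge0$, and *very free* if they are $\ge1$.

Let $\mathcal M_m$ be the stack of $m$-pointed stable maps of genus 0 for which $T_X$ is nef on every component. It is a smooth Deligne–Mumford stack, and each evaluation $\mathcal M_m\to X$ is smooth. Maps with irreducible domain are dense in it. Each node contributes the product of its two tangent lines to the normal space of a boundary stratum.

An irreducible stack is *rationally connected* if a smooth projective model of its coarse space is. A smooth irreducible stack containing a very free curve is rationally connected. We use the standard theory from [Kol1], and the following.

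**Fact** [GHS]. *If a dominant map has rationally connected base and general fibre, its source is rationally connected. The base of a maximal rationally connected (MRC) fibration is not uniruled. A rationally connected variety over the function field of a curve has Zariski dense rational points* (see also [Kol1, IV.6.10]).

At a point $(\ell,p)\in U$ we have $T_{\mathrm{ev}}=H^0(\ell^*T_X(-p))/H^0(T_{\mathbb P^1}(-p))$. As $p$ varies, both spaces form sums of copies of $\mathcal O(-1)$. Hence

$$T_{\mathrm{ev}}\ \text{restricts to a sum of copies of }\mathcal O(-1)\text{ on every fibre of }\pi.\tag{1.1}$$

**Lemma 1.1.** *Let $W\to M\to X$ be maps of irreducible stacks, with $M$ smooth. If $W\to X$ is dominant with irreducible general fibre, so is $M\to X$.*

*Proof.* Let $X'$ be the normalization of $X$ in the algebraic closure of $\mathbb C(X)$ in $\mathbb C(M)$; call it the *Stein factor* of $M$. Since $M$ is normal, it maps to $X'$. Then $W$ dominates $X'$, which forces $X'=X$. ∎

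### 1.2. Gluing

Stable maps of degree $e$ and genus 0 to $\mathbb P^1$ form an irreducible stack. So their compositions with curves of $F$ lie in one connected component of $\mathcal M_0$. This is $M^e$, and $M^e_m\subset\mathcal M_m$ is its preimage.

From here to the end of Section 3, assume (C) and (T).

Pointed covers form a stack over $U$ with irreducible fibres. By Lemma 1.1, the general fibre of $M^e_1\to X$ is irreducible. Hence $M^e_1\times_XM^k_1$, which is smooth over $X$, is irreducible. It contains pairs of covers of one curve, so gluing maps it to $M^{e+k}$.

Write $M^e(x_1,\dots,x_m)$ for a fibre of $M^e_m\to X^m$. A dot in place of $x_i$ leaves that point free. The fixed points are always very general, so these stacks are smooth. Denote by $\sigma\cdot\eta$ the result of gluing the last marked point of $\sigma$ to the first marked point of $\eta$.

For $y\in X$ choose $\ell_y\in U$ over $y$. Let $\eta_1$ consist of a 2-pointed component contracted to $y$, with $\ell_y$ attached. Put $\eta_k=\eta_1\cdots\eta_1$, with $k$ factors. Define the *vertex operator*

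$$V\colon M^e(\dots,y)\to M^{e+1}(\dots,y),\qquad V\sigma=\sigma\cdot\eta_1 .$$

Thus $V^k\sigma=\sigma\cdot\eta_k$. One can apply $V$ in the same way at any marked point whose image is fixed.

Let $h\colon\mathbb P^1\to X$ be a pointed curve in $M^e(\dots,y)$, and put

$$W_h=U\times_X\mathbb P^1.$$

This stack is smooth over $\mathbb P^1$. Its general fibre is irreducible, because $h$ passes through $y$. So $W_h$ is irreducible. It parameterizes the ways of attaching a curve of $F$ to $h$, and maps to $M^{e+1}(\dots,y)$. Its image contains $Vh$.

### 1.3. Irreducibility

The following monodromy argument is in the spirit of [Kol2].

**Proposition 1.2.** *For every $m$ and $e\gg0$, the map $M^e_m\to X^m$ is dominant with irreducible general fibre.*

*Proof.* Compose $\mathrm{ev}\circ\zeta$ with a cover of degree $m$. The summands of $T_X$ become $\ge m$, so the evaluation at $m$ points is smooth there. Applying $V$ gives dominance in all larger degrees.

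Irreducibility is known for $m\le1$. Let $m\ge2$, let $x\in X^{m-1}$ be very general, and put $Y_e=M^e(x,\cdot)$. This is the universal curve over $M^e(x)$, so by induction it is irreducible for $e\gg0$. Let $X_e\to X$ be its Stein factor.

The operator $V$ at $x_1$ induces finite surjections $X_e\to X_{e+1}$. They are isomorphisms for $e\gg0$. Let $X'$ be the stable value. We must show that $X'=X$.

Take a general $(\ell,t)\in U$, and any $z'\in X'$ over $z=\ell(t)$. Choose $h\in Y_e$ over $z'$, with irreducible domain. Attach $\ell$ to $h$ at the last marked point, and let this marked point run along $\ell$. We obtain a map $\mathbb P^1\to Y_{e+1}\to X'$ which lifts $\ell$.

The member with parameter $t$ lies in the image of $W_h$. The map $W_h\to X'$ takes values in the finite fibre over $z$, so it is constant. Its value at $Vh$ is $z'$. Thus $\ell$ lifts through every point over $z$, and $X'\to X$ has trivial monodromy along $\ell$.

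Suppose that $X'\to X$ has a branch divisor $D$. The class $\kappa\ell$ is represented by a very free curve, so $D\cdot\ell>0$. Since $\mathrm{ev}$ is smooth, a general $\ell$ meets $D$ transversally at general points of its components. The monodromy along $\ell$ is then nontrivial, a contradiction.

By purity, $X'\to X$ is étale. The manifold $X$ is rationally connected, hence simply connected, so $X'=X$. ∎

## 2. Meromorphic functionals

In this section $Q$ is a smooth projective variety which is not uniruled. We study rational maps to $Q$.

### 2.1. Rigid values

Call $q\in Q$ *rigid* if no rational curve passes through it. A very general point is rigid.

**Lemma 2.1.** *Let $M$ be a smooth irreducible stack, $\Phi\colon M\dashrightarrow Q$ a rational map, and $q$ a rigid point.*

1. *If $(\mu,q)$ lies in the closure of the graph of $\Phi$, then $\Phi$ is defined at $\mu$.*
2. *Let $W\to M$ be a morphism with $W$ irreducible and rationally connected. If $\Phi$ takes the value $q$ at one point of the image, then it is defined and equal to $q$ on the whole image.*

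*Proof.* On an étale chart, resolve $\Phi$ by blow-ups with smooth centres. The fibre over $\mu$ is rationally chain connected, so its image in $Q$ is $\{q\}$. Zariski's main theorem gives (1).

In (2), $\Phi$ induces a rational map $W\dashrightarrow Q$. The closure of its image is rationally chain connected and contains $q$, so it is a point. Now apply (1). ∎

### 2.2. Functionals of two variables

The next lemma is related to the rigidity theorem of [HKP].

**Lemma 2.2.** *Let $Y_1,Y_2$ be projective manifolds and $f\colon Y_1\times Y_2\dashrightarrow Q$ a rational map. Suppose that $f$ is dominant in each variable for a general value of the other. Then $h^0(Y_1,\Omega^1)\ge\dim Q$.*

*Proof.* Let $r=\dim Q>0$. For a general $\eta\in Y_2$, the map $f$ is regular along $Y^\circ\times\{\eta\}$, where $Y_1\smallsetminus Y^\circ$ has codimension at least 2. Let $f_\eta\colon Y^\circ\to Q$ be the restriction.

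Differentiating along $r$ suitable tangent vectors at $\eta$ gives a generic isomorphism $\mathcal O^r\to f_\eta^*T_Q$. Its determinant is a nonzero section of $f_\eta^*(-K_Q)$.

A very general complete intersection curve $\Gamma\subset Y_1$ lies in $Y^\circ$, and $f_\eta(\Gamma)$ contains a rigid point. By [MM], a $K_Q$-negative curve has a rational curve through each of its points. Therefore $f_\eta^*K_Q\cdot\Gamma\ge0$, and the determinant vanishes on no divisor.

So $f_\eta^*\Omega^1_Q$ is trivial. It injects into $\Omega^1_{Y^\circ}$, and the resulting $r$ forms extend to $Y_1$. ∎

### 2.3. The vertex operator

**Proposition 2.3.** *Fix $m\ge1$. Let $e\gg0$, $k\ge1$, and let $x\in X^m$ be very general. If $\Phi\colon M^{e+k}(x)\dashrightarrow Q$ is dominant, then $\Phi\circ V^k\colon M^e(x)\dashrightarrow Q$ is defined and dominant. The bound on $e$ does not depend on $k$ or $\Phi$.*

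*Proof.* We first break a curve of $F$ off a general curve.

**Lemma 2.4.** *For $e\gg0$, a general $h\in M^{e+1}(x)$ is joined, by an open subset of $\mathbb P^1$ mapping to $M^{e+1}(x)$, to a member of $W_{h'}$. Here $h'\in M^e(x)$ has irreducible domain, and $W_{h'}$ is rationally connected.*

*Proof.* Any $\xi\colon\mathbb P^1\to U$ has a *scroll* $\Sigma=\mathbb P^1\times_FU$. This is a $\mathbb P^1$-bundle with fibre class $f$, a map $g\colon\Sigma\to U$, and a section $\sigma$ with $g|_\sigma=\xi$. By (1.1), $g^*T_{\mathrm{ev}}(\sigma)$ is pulled back from the base. So for any section $D\in|\sigma+jf|$, $j\in\mathbb Z$,

$$g^*T_{\mathrm{ev}}|_D=(\xi^*T_{\mathrm{ev}})(-j),\qquad \deg g^*T_\pi|_D=D^2=\sigma^2+2j.\tag{2.1}$$

Write $e+1=N\kappa+j$ with $1\le j\le\kappa$. We may assume $N>\kappa+m$. Let $\xi$ be $\zeta$ composed with a cover of degree $N$. Then $\sigma^2\ge N$, and the summands of $\xi^*T_{\mathrm{ev}}$ are at least $N$. The bundle $\xi^*T_U$ is ample, and hence so is its quotient $\xi^*\pi^*T_F$.

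For $i\ge0$, a general member of $|\sigma+if|$ is a section. On it $T_U$ is an extension of ample bundles, so it maps to a free curve in $X$. This curve degenerates to $\mathrm{ev}\circ\xi$ with $i$ curves of $F$ attached, so it lies in $M^{N\kappa+i}$.

Choose a section $\sigma_1\in|\sigma+jf|$. By (2.1), $T_{\mathrm{ev}}$ is ample on it. So $\mathrm{Mor}(\mathbb P^1,U)\to\mathrm{Mor}(\mathbb P^1,X)$ is smooth at $g|_{\sigma_1}$. Thus a general $h\in M^{e+1}$ equals $\mathrm{ev}\circ\xi'$ for a general deformation $\xi'$ of $g|_{\sigma_1}$. Let $(\Sigma',\sigma')$ be the scroll of $\xi'$.

Sections in $|\sigma_1-f|$ have nef normal bundle, so they deform to $\Sigma'$. Hence a general $D\in|\sigma'-f|$ is a section which maps to a curve $h'\in M^e$. By (2.1), $T_{\mathrm{ev}}$ is ample on $D$.

Since $\mathcal O(-f)$ has no cohomology, restriction identifies $|\sigma'-f|$ with the complete linear system of degree $\sigma'^2-1\ge m$ on $\sigma'$. Therefore $m$ general marked points of $\sigma'$ lie on a general $D$.

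Consider the pencil spanned by $\sigma'$ and the union of $D$ with a general fibre. It has the marked points among its base points, and joins $h$ to a member of $W_{h'}$. Finally, $D$ gives a section of $W_{h'}\to\mathbb P^1$ with ample normal bundle. So $W_{h'}$ is rationally connected. ∎

Let $k=1$. For very general $h$ the value $q=\Phi(h)$ is rigid. Apply Lemma 2.1(2) to the pencil, and then to $W_{h'}$. It follows that $\Phi$ is defined at $Vh'$, with value $q$. These values are dense in $Q$, which proves the case $k=1$.

For $k>1$, the map $\Psi=\Phi\circ V^{k-1}$ is dominant by induction, and hence so is $\Psi\circ V$. For very general $h$, the value $q=\Psi(Vh)$ is rigid, and $(V^kh,q)$ lies in the closure of the graph of $\Phi$. Lemma 2.1(1) finishes the proof. ∎

## 3. Rational connectedness

In this section we prove Theorem 0.3 by induction on the number of marked points. Rational connectedness is an open condition in smooth projective families, so it suffices to treat very general fibres.

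### 3.1. No marked points

**Proposition 3.1.** *$M^e$ is rationally connected for $e\ge3$.*

*Proof.* Consider $e$ curves of $F$ attached to one smooth contracted component. They are parameterized by

$$S=(U\times_X\dots\times_XU)\times M_{0,e}.$$

The first factor is smooth and irreducible, and contains the very free curve $(\zeta,\dots,\zeta)$. So $S$ is rationally connected.

Let $\gamma$ be this curve, with constant second coordinate. On $\gamma$ the bundle $T_S$ is nef. The normal bundle of $S\to M^e$ restricts to $(\zeta^*T_\pi)^{\oplus e}$, which is ample. Hence the sections of $\gamma^*T_{M^e}$ whose value at $0$ lies in $T_S$ span the fibre at $\infty$.

Deformations of $\gamma$ in $M^e$ with $\gamma(0)\in S$ are unobstructed. So they reach a very general point of $M^e$.

Let $\Phi\colon M^e\dashrightarrow Q$ be the MRC fibration. By Lemma 2.1(2), every very general value of $\Phi$ is attained on $S$, and $\Phi$ is constant on $S$. So $Q$ is a point. ∎

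### 3.2. The Albanese variety

Let $m\ge1$, and let $(x,y)\in X^{m-1}\times X$ be very general. By induction, $M^e(x)$ is rationally connected for $e\gg0$. Then so is its universal curve $Y=M^e(x,\cdot)$.

For $e,k\gg0$, let

$$B\subset Y\times_XM^k(\cdot,y)$$

be the open set of pairs $(\sigma,\eta)$ such that $Y\to X$ is smooth at $\sigma$. Denote the gluing point by $z\in X$. Concatenation $(\sigma,\eta)\mapsto\sigma\cdot\eta$ maps $B$ to $M^{e+k}(x,y)$.

The projection $B\to M^k(\cdot,y)$ is smooth. Its base and its general fibre $M^e(x,z)$ are irreducible, so $B$ is irreducible. Its fibre over $\eta_k$ is $M^e(x,y)$, and on this fibre concatenation is $V^k$.

**Proposition 3.2.** *The Albanese variety of $M^E(x,y)$ is trivial for $E\gg0$.*

*Proof.* Write $E=e+k$ with $e,k\gg0$. Let $A$ be the Albanese variety of a smooth projective model. The map $\alpha\colon M^E(x,y)\to A$ is regular, since its source is smooth.

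For general $z$, both $M^e(x,z)$ and $M^k(z,y)$ are irreducible. A map from a product to an abelian variety is a sum, so on their product

$$\alpha(\sigma\cdot\eta)=u_z(\sigma)+v_z(\eta).$$

Choose a variety $R\to M^k(\cdot,y)$ which is generically finite of degree $w>0$ over $X$. Consider the rational map

$$Y\dashrightarrow A,\qquad \sigma\mapsto\sum_{\eta\in R_z}\alpha(\sigma\cdot\eta).$$

It is constant, because $Y$ is rationally connected. On $M^e(x,z)$ it equals $wu_z$ plus a constant. So $u_z$ is constant.

Thus the derivative of $\alpha(\sigma\cdot\eta)$ along the fibres of $B\to M^k(\cdot,y)$ vanishes generically, and hence everywhere. In particular $\alpha\circ V^k$ is constant. But $\alpha$ factors through the MRC quotient, which $V^k$ dominates by Proposition 2.3. So $\alpha$ is constant. ∎

### 3.3. The induction step

*Proof of Theorem 0.3.* Take $e,k\gg0$, and let $\Phi\colon M^{e+k}(x,y)\dashrightarrow Q$ be the MRC fibration. We show that $Q$ is a point.

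*Case $m=1$.* For $\sigma\in M^e(y)$ and $\eta\in M^k(y)$, attach both to a contracted component carrying the marked point. Call the result $\sigma\vee\eta$.

First let $\eta$ consist of $k$ copies of $\ell_y$ on a contracted component. Then $\sigma\vee\eta$ and $V^k\sigma$ differ only in their contracted parts. They belong to one family parameterized by the rational variety $\overline M_{0,k+2}$. By Proposition 2.3 and Lemma 2.1(2), the map $\sigma\mapsto\Phi(\sigma\vee\eta)$ is defined and dominant.

By semicontinuity of the rank of the differential, this remains true for general $\eta$. By symmetry, the map is dominant in $\eta$ as well. Lemma 2.2 bounds $\dim Q$ by the irregularity of $M^e(y)$, which is zero by Proposition 3.2.

*Case $m=2$.* On the fibre of $B$ over $\eta_k$, the map $\Phi(\sigma\cdot\eta)$ equals $\Phi\circ V^k$, which is dominant. So at a general point of $B$ it is defined, and its derivative in $\sigma$, with $\eta$ fixed, is surjective.

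Interchange the two factors, applying $V$ at $x$. The corresponding irreducible open set $B'$ meets $B$, since both contain the pairs with general $z$. So at a general point the derivative in $\eta$ is surjective too.

Therefore $M^e(x,z)\times M^k(z,y)\dashrightarrow Q$ is dominant in each variable for very general $z$. Lemma 2.2 and Proposition 3.2 again give $\dim Q=0$.

*Case $m\ge3$.* The general fibre of $B\to Y$ is $M^k(z,y)$, which is rationally connected by the previous case. So $B$ is rationally connected.

The map $V^k$ factors through $B$, and $\Phi\circ V^k$ is dominant. In particular $\Phi$ takes a rigid value on $B$. By Lemma 2.1(2) it is constant on $B$, so $Q$ is a point. ∎

*Proof of Corollary 0.4.* Adding general constant loops, we may assume $m\ge3$. Choose $\Omega$ so that the fibres of $M^e_m\to X^m$ over it are rationally connected, and their general members have irreducible domain.

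The fibre over the $\mathbb C(Z)$-point $(\varphi_1,\dots,\varphi_m)$ has dense rational points. Choose one with irreducible domain. It has no automorphisms, so it is a pointed map $\mathbb P^1\to X$ over $\mathbb C(Z)$. ∎

## 4. Twisting surfaces on 2-Fano manifolds

In this section $X$ is a 2-Fano manifold of dimension $n\ge2$, and $F$ is a minimal family. We do not assume (C). We build a very twisting surface from a suitable rational curve in the space of minimal curves through a point.

### 4.1. Minimal curves through a point

Let $H$ be a component of a general fibre of $\mathrm{ev}$, and let $d=\dim H$. It is a projective manifold. Put $L=T_\pi^{-1}|_H$. On a general curve of $F$ one has $T_X=\mathcal O(2)\oplus\mathcal O(1)^d\oplus\mathcal O^{n-1-d}$ [Kol1, IV.2.9].

**Lemma 4.1.** $d\ge1$.

*Proof.* Suppose $d=0$. Complete a general one-parameter subfamily of $F$ to a family of stable maps over a smooth curve $C$. Let $\Sigma$ be the minimal resolution of its total space, and $\phi\colon\Sigma\to X$ the resulting generically finite map. Put $K=K_{\Sigma/C}$. Then $K^2\le0$, and $K\cdot\Gamma\ge0$ for each fibre component $\Gamma$ contracted by $\phi$.

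The saturation of $\mathcal O(-K)$ in $\phi^*T_X$ is $\mathcal O(D-K)$, where $D\ge0$ is supported on contracted fibre components. Thus $(D-K)^2\le0$.

The quotient $N$ is torsion free and trivial on the general fibre. So $c_1(N)^2\le0$. If the discriminant of $N$ were negative, Bogomolov's theorem [HL, 7.3.3] would give a subsheaf of positive degree on the general fibre. Hence $\mathrm{ch}_2(N)\le0$.

It follows that $\mathrm{ch}_2(\phi^*T_X)\le0$, a contradiction. ∎

**Fact** [AC1, main theorem and Section 2]. *The bundle $L$ is the pull-back of $\mathcal O(1)$ under a finite map $\tau$ from $H$ to a projective space. The manifold $H$ is Fano, and $-2K_H-dL$ is ample. If $H$ has Picard number greater than 1, then $(H,L)$ is one of the following:*

* *$\mathbb P^a\times\mathbb P^a$ or $\mathbb P^{a+1}\times\mathbb P^a$, with $\mathcal O(1,1)$;*
* *a smooth divisor of type $(1,1)$ in $\mathbb P^{a+1}\times\mathbb P^{a+1}$, with $\mathcal O(1,1)$;*
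* *the blow-up of $\mathbb P^{2a+1}$ along $\mathbb P^{a-1}$, with $L$ of degree 2 on a general line;*
* *the product of $\mathbb P^a$ and a smooth quadric of dimension $a+1$, with $\mathcal O(1,1)$.*

Ampleness of $-2K_H-dL$ says that on every rational curve $b$ the *average* summand of $T_H$ exceeds $(L\cdot b)/2$. We need one curve on which all summands do.

**Proposition 4.2.** *There is $b\colon\mathbb P^1\to H$ such that every summand of $b^*T_H$ is greater than $(L\cdot b)/2$.*

The proof is given in Section 4.4.

### 4.2. From slopes to summands

The following is a form of the Grauert–Mülich argument; compare [OSS] and [PRT].

**Lemma 4.3.** *Let $G$ be a family of free curves $\lambda$ on $H$, and $c\in\mathbb R$. Suppose $c_1(\mathcal Q)\cdot\lambda>c\operatorname{rk}\mathcal Q$ for every nonzero torsion-free quotient $\mathcal Q$ of $T_H$. Then for some $N>0$ there is a rational curve $b\equiv N\lambda$ on which all summands of $T_H$ exceed $cN$.*

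*Proof.* Degrees are integers and ranks are bounded. So the hypothesis holds with $c+\varepsilon$ in place of $c$, for some $\varepsilon>0$.

For a general $y\in H$, take $j$ curves from each component of the space of curves of $G$ through $y$. Attach all $N$ of them to a pointed contracted component. These stable maps form an irreducible family with irreducible general fibre over $H$.

Let $P$ be the space of free parameterized curves in the component which smooths them. By Lemma 1.1, the smooth evaluation $\epsilon\colon P\times\mathbb P^1\to H$ has irreducible general fibre.

Shrink $P$ so that the summands $a_1\ge\dots\ge a_d$ of $T_H$ are constant. Let $r$ be the last index with $a_r\ge a_{r+1}+2$, or $r=0$ if there is none. The first $r$ summands form a subbundle $\mathcal S\subset\epsilon^*T_H$. Its derivative along the fibres of $\epsilon$ is a map

$$T_\epsilon\to\mathcal Hom(\mathcal S,\epsilon^*T_H/\mathcal S).$$

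On $\{b\}\times\mathbb P^1$, the source is an extension of $T_{\mathbb P^1}$ by copies of $\mathcal O(-1)$. The target has summands $\le-2$. So the derivative vanishes.

Hence $\mathcal S$ descends to a saturated subsheaf of $T_H$. Let $\mathcal Q$ be the quotient. A general $b$ avoids the singular locus of $\mathcal Q$, which has codimension at least 2. Thus $b^*\mathcal Q=\bigoplus_{i>r}\mathcal O(a_i)$. Consecutive summands here differ by at most 1, so $a_d\ge(c+\varepsilon)N-d$. Take $j$ large. ∎

### 4.3. Picard number one

We use two more standard results.

**Fact** [Kol1, IV.4.14]. *On a projective manifold of Picard number one, two general points are joined by a chain of general members of any given family of free rational curves.*

**Fact** (theorem on tangencies [Zak]). *Let $\mathcal C$ be a smooth irreducible projective variety of dimension $p$ in a projective space. A linear space of dimension $l$ which does not contain $\mathcal C$ is tangent to $\mathcal C$ along a set of dimension at most $l-p$.*

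Applying the second fact to slopes of tangent bundles is an idea of Hwang and Mok; see [Hw].

**Lemma 4.4.** *Suppose that $H$ has Picard number one, and has a minimal family $G$ of curves $\lambda$ with $L\cdot\lambda=1$. Then $c_1(\mathcal Q)\cdot\lambda>\frac12\operatorname{rk}\mathcal Q$ for every nonzero torsion-free quotient $\mathcal Q$ of $T_H$.*

*Proof.* Put $p=-K_H\cdot\lambda-2$. Ampleness of $-2K_H-dL$ gives

$$2p+4>d.\tag{4.1}$$

Let $y\in H$ be general, so that $\tau$ is unramified at $y$. A curve $\lambda\in G$ through $y$ maps isomorphically onto a line, and its normal bundle injects into that of the line. Hence $T_H|_\lambda=\mathcal O(2)\oplus\mathcal O(1)^p\oplus\mathcal O^{d-1-p}$. Denote the ample part by $T^+$.

Such a curve is determined by its tangent direction at $y$, also infinitesimally. So these directions form a smooth projective subvariety $\mathcal C\subset\mathbb P(T_yH)$ of pure dimension $p$. The tangent space to its affine cone at the direction of $\lambda$ is $T^+_y$ [Hw].

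Measure slopes by degree on $\lambda$. The slope of $T_H$ exceeds $1/2$. Let $\mathcal F\ne0$ be the part of the Harder–Narasimhan filtration with slopes greater than $1/2$. Suppose that $\mathcal Q=T_H/\mathcal F$ has rank $s>0$. All subsheaves of $\mathcal Q$ have slope at most $1/2$.

All slopes of $\Lambda^2\mathcal F$ modulo torsion exceed 1. So the bracket $\Lambda^2\mathcal F\to\mathcal Q$ vanishes, and $\mathcal F$ is a foliation. A general $\lambda$ lies in its regular locus. It is not tangent to $\mathcal F$, since chains of such curves cannot stay in one leaf.

Let $r$ be the rank of $T^+\to\mathcal Q|_\lambda$. The image is ample and has a summand $\ge2$, so its degree is at least $r+1$. Since $\mathcal Q|_\lambda$ is nef,

$$2r+2\le2c_1(\mathcal Q)\cdot\lambda\le s.\tag{4.2}$$

By (4.1) and $s\le d$, we have $r\le p$. The cone over each component of $\mathcal C$ has $r$-dimensional image in $\mathcal Q_y$. There are three cases.

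*Case 1: $\mathcal C$ is reducible.* Consider the fibre of each cone over $0\in\mathcal Q_y$. It shows that each component meets $\mathbb P(\mathcal F_y)=\mathbb P^{d-s-1}$ in dimension at least $p-r\ge0$. By (4.1) and (4.2), $2(p-r)\ge d-s-1$. So two components meet, contradicting smoothness.

In the remaining cases $\mathcal C$ is irreducible. For general $\lambda$ put $\Lambda=\mathcal F_y+T^+_y$. It has dimension $d-s+r$.

*Case 2: $\mathcal C\not\subset\mathbb P(\Lambda)$.* The space $\mathbb P(\Lambda)$ is tangent to $\mathcal C$ along a general fibre of $\mathcal C\dashrightarrow\mathbb P(\mathcal Q_y)$. This fibre has dimension $p+1-r$. The theorem on tangencies gives

$$p+1-r\le d-s+r-1-p.$$

Together with (4.2) this gives $2p+4\le d$, contradicting (4.1).

*Case 3: $\mathcal C\subset\mathbb P(\Lambda)$.* Then $\Lambda/\mathcal F_y$ is the span of the image of $\mathcal C$, so it does not depend on $\lambda$. These spans define a saturated subsheaf of $\mathcal Q$ of rank $r$. On a general $\lambda$ it contains the image of $T^+$. So its slope exceeds 1, a contradiction.

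Hence $\mathcal F=T_H$. ∎

### 4.4. Construction of the surface

*Proof of Proposition 4.2.* If $d=1$, take $b$ to be an isomorphism. Let $d\ge2$.

Suppose first that $H$ has a very free curve $\lambda$ with $L\cdot\lambda=2$. Its deformations through a general point have general tangent direction. So any nonzero torsion-free quotient $\mathcal Q$ of $T_H$ is ample on a general $\lambda$, and receives a nonzero map from $T_{\mathbb P^1}$. Thus $c_1(\mathcal Q)\cdot\lambda>\operatorname{rk}\mathcal Q$. Apply Lemma 4.3 with $c=1$.

This covers the first three items in the list of Section 4.1. In each of them, two general points lie on an irreducible rational curve of degree 2.

For the last item, take a double cover of a rational normal curve in $\mathbb P^a$, and an $(a+1)$-fold cover of a smooth conic in the quadric. All summands equal $2a+2$, while $L\cdot b=4a+2$.

Finally, let $H$ have Picard number one, and let $\lambda$ be a general member of a minimal family. Then $T_H|_\lambda=\mathcal O(2)\oplus\mathcal O(1)^p\oplus\mathcal O^{d-1-p}$, with $2(p+2)>d\,(L\cdot\lambda)$. If $L\cdot\lambda\ge2$, this forces $p=d-1$ and $L\cdot\lambda=2$, a case already treated. If $L\cdot\lambda=1$, apply Lemma 4.4, and then Lemma 4.3 with $c=1/2$. ∎

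*Proof of Theorem 0.5.* Take $b$ from Proposition 4.2 and compose it with a cover of degree 4. Then $\kappa=\frac12L\cdot b+1$ is an integer, and all summands of $b^*T_H=b^*T_{\mathrm{ev}}$ exceed $\kappa$.

Let $A$ be a cover of degree $\kappa$ of a fibre of $\pi$ which meets $b$. Both $b$ and $A$ are free curves in $U$. So their union is smoothed by a map to $U$ from a smooth surface fibred over a disc. On this surface $A$ is a $(-1)$-curve.

Consider the bundle $T_{\mathrm{ev}}(-\kappa A)$ on the surface. By (1.1) it is trivial on $A$, and by the choice of $\kappa$ it is ample on $b$. By semicontinuity, $T_{\mathrm{ev}}$ is ample on a general fibre $\zeta$.

Also $\deg\zeta^*T_\pi=2\kappa-L\cdot b=2$. Finally, $\mathrm{ev}$ contracts $b$. So $\mathrm{ev}\circ\zeta$ is a deformation of a $\kappa$-fold cover of a curve of $F$, and lies in $M^\kappa$. ∎

*Proof of Corollary 0.6.* For $X=\mathbb P^1$, condition (T) holds with $\zeta$ an isomorphism. Otherwise take $\zeta$ from Theorem 0.5.

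Chains of curves of $F$ join two general points. By gluing, $M^e_2\to X^2$ is dominant for $e\gg0$. So a general member of $M^e$ is very free.

Compose $\zeta$ with a cover of large degree $N$. Since $T_{\mathrm{ev}}$ is ample on it, it deforms to a very twisting map over a general member of $M^{N\kappa}$. Thus (T) holds, and Theorem 0.3 applies. ∎
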